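\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\rd{\mathrm{d}}
\def\eps{\varepsilon}
\def\SL{\mathrm{SL}}
\def\cC{\mathcal{C}}

\title{Rapid mixing for certain smooth flows of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a $C^\infty$ volume-preserving flow on a closed manifold which has zero topological entropy, and for which the correlations of all smooth observables decay faster than any power of time. More precisely, we consider a badly approximable $\alpha$, a compact homogeneous space $Y$ and a smooth cocycle $A$ with values in a product of copies of $\SL_2(\R)$. The flow is a special flow over
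$$
T_A(x,y)=(x+\alpha,A(x)y).
$$
We give a condition on $A$ under which such flows are rapidly mixing, and we show that it is compatible with the vanishing of all Lyapunov exponents. Thus, while exponential mixing implies the Bernoulli property, rapid mixing does not even imply positive entropy.
\end{abstract}

\tableofcontents

\section{Introduction}

A smooth system can be called chaotic in two ways. It may have strong measure-theoretic properties, such as positive entropy, the $K$-property or the Bernoulli property. Or its correlations may decay quickly. A basic problem of smooth ergodic theory is to decide how much of the first kind of randomness is forced by the second.

Much of what is known comes from skew products. Dong and Kanigowski \cite{DK} considered extensions of a hyperbolic map by a zero-entropy flow, driven by an aperiodic cocycle of zero mean. They proved the Bernoulli property when the fiber flow equidistributes much faster than its orbits diverge. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR} saw in this and related results a competition between the rate of mixing and the growth along the zero Lyapunov exponents. They showed that an exponential rate always wins: an exponentially mixing $C^{1+}$ diffeomorphism preserving a smooth measure is Bernoulli, and in particular it has positive entropy. They also asked whether the exponential rate is optimal. In the other direction, Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN} found, for every $R$, a non-Bernoulli system mixing at the rate $n^{-R}$. These systems have the $K$-property, and their dimension grows with $R$.

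For smooth volume-preserving systems of zero entropy, all the rates known to us are at best polynomial. This is the case for horocycle flows \cite{Ra} and their time changes \cite{FU}, for Kochergin flows \cite{Fa} and for time changes of Heisenberg nilflows \cite{FK}. Unipotent flows achieve any given power if the dimension is large enough \cite{Oh}. On the other hand {\em rapid mixing}, that is, decay faster than every power for smooth observables, is the rate established by Dolgopyat \cite{Do} for typical Axiom A flows. One is therefore led to ask whether rapid mixing requires positive entropy.

We show that it does not. Our examples are special flows over skew products with the following data:
\begin{itemize}
\item the base is a badly approximable rotation of the circle;
\item the fiber is a compact homogeneous space, acted on by a product of copies of $\SL_2(\R)$;
\item the cocycle is {\em quasi-diagonal} (see Definition \ref{def:qd}) and grows subexponentially;
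\item the roof function depends only on the fiber coordinate.
\end{itemize}

The closest earlier construction is that of zero-entropy systems with the central limit theorem in \cite{DDKN}. There an exponentially mixing $\R^d$-action is driven by a zero-mean cocycle over a Diophantine translation. Those systems have only finite smoothness, because a $C^\infty$ cocycle of this kind is a coboundary. They are not mixing, because the translation is a factor. Zero-entropy systems with the central limit theorem are now known even in the analytic category (see \cite{GB} and the references there). To our knowledge, the flow constructed below is the first rapidly mixing smooth volume-preserving system of zero entropy.

\subsection{Main results}

\begin{definition}\label{def:rapid}
A smooth flow $(K_t)$ on a closed manifold $M$, preserving a probability measure $m$, is {\em rapidly mixing} if for every $R>0$ there are $k$ and $C$ such that
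$$
\Big|\int\Phi\cdot\Psi\circ K_t\,\rd m-\int\Phi\,\rd m\int\Psi\,\rd m\Big|\le C\,t^{-R}\,\|\Phi\|_{C^k}\|\Psi\|_{C^k}
$$
for all $\Phi,\Psi\in C^k(M)$ and $t\ge1$. The same definition applies to diffeomorphisms.
\end{definition}

\begin{theorem}\label{main}
There is a closed connected manifold $M$ and a $C^\infty$ flow $(K_t)$ on $M$, preserving a smooth positive probability volume $m$, such that
\begin{itemize}
\item[(1)] $(K_t,M,m)$ is rapidly mixing;
\item[(2)] all Lyapunov exponents of all invariant measures of $(K_t)$ vanish, and its topological entropy is zero.
\end{itemize}
The same is then true of the diffeomorphism $K_1$.
\end{theorem}

We deduce this from a criterion for rapid mixing and from an existence result. To state them, let $G_0,G_1,\dots,G_d$ be the copies of $\SL_2(\R)$ that form the diagonal blocks of $\SL_{2d+2}(\R)$. Put
$$
G=G_1\times\dots\times G_d,\qquad Y=\SL_{2d+2}(\R)/\Gamma,
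$$
where $\Gamma$ is a cocompact lattice (such lattices exist by \cite{Bo}). Let $\nu$ be the Haar probability measure on $Y$. The group $G_0$ takes no part in the dynamics, but it is used in the proof. We write
$$
a_h=\begin{pmatrix}e^{h/2}&0\\0&e^{-h/2}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
v_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},
$$
and $a(\tau)=(a_{\tau^1},\dots,a_{\tau^d})\in G$ for $\tau\in\R^d$.

Let $\T=\R/\Z$. Let $\alpha$ be badly approximable, so that $|k\alpha-l|\ge c/|k|$ for all integers $l$ and $k\neq0$. For $A\in C^\infty(\T,G)$ define
$$
T_A(x,y)=(x+\alpha,A(x)y)\qquad\text{on }Z=\T\times Y.
$$
Then $T_A^n(x,y)=(x+n\alpha,A_n(x)y)$, where $A_0=I$,
$$
A_n(x)=A(x+(n-1)\alpha)\cdots A(x),\qquad A_{-n}(x)=A_n(x-n\alpha)^{-1}\qquad(n\geq1).
$$
Throughout the paper $\eps=10^{-4}$.

\begin{definition}\label{def:qd}
The cocycle $A$ is {\em quasi-diagonal} if there are positive constants $c,C_0,C_1,\dots$ with the following property. For every $n\ge1$ there are smooth maps $W_s:\T\to G$ and $\tau_s:\T\to\R^d$, $0\le s\le n$, which may depend on $n$, such that $\tau_0=0$ and
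\begin{itemize}
\item[(\textbf{A})] $A_s=W_s\,a(\tau_s)\,W_0^{-1}$ for $s\leq n$, and $|\tau_{s+1}-\tau_s|\le C_0$ for $s<n$;
\item[(\textbf{B})] $\|W_s\|_{C^r}+\|\tau_s\|_{C^r}\le C_r\exp(C_0n^\eps)$ for all $r\ge0$;
\item[(\textbf{C})] if $n\geq C_0$, then for every $x$ at least two coordinates of $\tau_n(x)$ have absolute value at least $c\,n^{1-\eps}$.
\end{itemize}
\end{definition}

Here $W_s$ is regarded as a matrix-valued function. Conditions (\textbf{A}) and (\textbf{B}) say that on a time interval of length $n$ the cocycle stays within distance $O(n^\eps)$ of a conjugate of the diagonal group. Condition (\textbf{C}) says that it travels much further than that along this group.

\begin{theorem}\label{criterion}
Let $A$ be quasi-diagonal. Let $\rho\in C^\infty(Y)$ be real and non-zero, with $\int\rho\,\rd\nu=0$ and $|\rho|\le1/2$. Then for all large $L\in\N$ the special flow over $T_A^L$ under the roof $(x,y)\mapsto1+\rho(y)$ is rapidly mixing.
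\end{theorem}

\begin{theorem}\label{existence}
Let $d=12$. Over every badly approximable rotation there is a quasi-diagonal cocycle $A\in C^\infty(\T,G)$ with $\sup_x\log\|A_n(x)\|=o(n)$.
\end{theorem}

The resulting flow also has the following properties.

\begin{corollary}\label{cor}
The flow in Theorem \ref{main} can be chosen so that the following hold.
\begin{itemize}
\item[(1)] For every real $\Phi\in C^\infty(M)$ of zero mean, $t^{-1/2}\int_0^t\Phi\circ K_s\,\rd s$ converges in law to a centered Gaussian. The variance is positive for some $\Phi$.
\item[(2)] If $B$ is a sufficiently hyperbolic automorphism of $\T^2$, then $B\times K_1$ is a volume-preserving partially hyperbolic diffeomorphism which is rapidly mixing and does not have the $K$-property.
\end{itemize}
\end{corollary}

\begin{remark}
As usual for rapid mixing, the regularity $k$ in Definition \ref{def:rapid} depends on $R$. We do not obtain a superpolynomial rate in one fixed $C^k$ norm, and we make no claim about mixing of higher order. The manifold $M$ has dimension $677$, which we have not tried to lower.
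\end{remark}

We briefly describe the proofs and the origin of the tools. Mixing of the special flow is governed by the correlations of $T_A$ twisted by $e^{i\xi S_n}$, where $S_n$ is the ergodic sum of $\rho$. For $|\xi|$ up to slightly more than $n^{-1/2}$ we expand these correlations to all orders (Section \ref{sec:small}). This uses the method of cumulants, as in \cite{BG,SS}. For larger $\xi$ we average along a horocycle flow in the fiber at many different scales, and show that a definite part of the $L^2$ norm is lost at each scale (Section \ref{sec:large}). The loss is measured by a periodic cycle functional in the sense of Katok and Kononenko \cite{KK}.

In Theorem \ref{existence} the diagonal part of the cocycle is a lacunary sum of circular motions, like the snowflake curves of Assouad \cite{As}. As a diagonal cocycle it would not be smooth. We produce each of its terms instead by extremely small unipotent perturbations, which are amplified by the preceding term. The scheme is a fibered version of the conjugation method of Anosov and Katok \cite{AK}. Amplification of $C^\infty$-small perturbations of quasi-periodic cocycles was used by Wang and You \cite{WY} to show discontinuity of Lyapunov exponents.

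\section{Preliminaries}

The letters $c,C$ denote positive constants, which may depend on $\alpha,A,Y,\rho$ and may change from line to line. We write $O(n^{-\infty})$ for a quantity that is $O(n^{-R})$ for every $R$. We also write $\nu(f)=\int f\,\rd\nu$ and $(f\circ g)(y)=f(gy)$. The $C^k$ norms on $Y$ are taken with respect to a basis of the vector fields that generate the action of $\SL_{2d+2}(\R)$.

\subsection{Special flows}\label{sec:special}

Let $T$ be a diffeomorphism of $Z$ preserving $\mu=\mathrm{Leb}\times\nu$, and regard $\rho$ as a function on $Z$. Put
$$
X_s=\rho\circ T^s,\qquad S_n=\sum_{s=0}^{n-1}X_s.
$$
Let $M$ be the quotient of $Z\times\R$ by the map $(z,s)\mapsto(Tz,s-1-\rho(z))$. This is a closed connected manifold. The measure $\mu\times\mathrm{Leb}$ descends to a smooth probability volume $m$. The translation $(z,s)\mapsto(z,s+t)$ descends to a smooth flow $K_t$ preserving $m$, called the special flow over $T$ under $1+\rho$.

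\subsection{The action on the fiber}

Fix $j\in\{0,\dots,d\}$ and regard $a_h,u_s,v_s$ as elements of $G_j$. Let $H,U,V$ be the vector fields on $Y$ generating these three flows. We will use the relations
\begin{equation}\label{eq:rel}
a_hu_sa_{-h}=u_{e^hs},\qquad a_hv_sa_{-h}=v_{e^{-h}s},
\end{equation}
\begin{equation}\label{eq:comm}
u_tv_s=v_{s/(1+st)}\,a_{2\log(1+st)}\,u_{t/(1+st)}\qquad(|st|<1).
\end{equation}

The only input from representation theory is the following classical estimate.

\begin{theorem}\label{thm:KS}
For every probability density $\beta$ on $G_j$ with respect to Haar measure, and every $f\in L^2(Y)$,
$$
\Big\|\int_{G_j}(f\circ g)\,\beta(g)\,\rd g-\nu(f)\Big\|_2\le C\|\beta\|_{L^{3/2}(G_j)}\|f\|_2.
$$
\end{theorem}

Indeed, $G_j$ is contained in a subgroup $\SL_2(\R)\ltimes\R^2$ of $\SL_{2d+2}(\R)$. By Moore's ergodicity theorem, $\R^2$ has no non-zero invariant vector in $L^2_0(Y)$. Therefore the representation of $G_j$ on $L_0^2(Y)$ is weakly contained in the regular representation (see \cite[Chapter V, \S3.3]{HT} and \cite{CHH}). For the regular representation the bound is the Kunze--Stein inequality \cite{KS}.

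\begin{lemma}\label{lem:gap}
For every $f\in L^2(Y)$,
$$
\|f-\nu(f)\|_2\le C\sup_{|s|\le1}\big(\|f\circ u_s-f\|_2+\|f\circ v_s-f\|_2\big).
$$
In particular $\|f-\nu(f)\|_2\le C(\|Uf\|_2+\|Vf\|_2)$ for $f\in C^1(Y)$.
\end{lemma}

\begin{proof}
We may assume $\nu(f)=0$. Choose a compactly supported $\beta$ for which the right side in Theorem \ref{thm:KS} is at most $\|f\|_2/2$. Then $\|f\|_2\le2\sup\|f\circ g-f\|_2$, where $g$ runs over the support of $\beta$. Each such $g$ is a product of boundedly many elements $u_s,v_s$ with $|s|\le1$.
\end{proof}

The next lemma involves only derivatives along $G_j$. This matters, because our functions will oscillate very fast along the other factors.

\begin{lemma}\label{lem:dec}
Let $h\in\R$, $D\ge0$ and $\Lambda\ge1$. Let $f,g\in C^1(Y)$ satisfy $|f|,|g|\le1$ and
$$
|Uf|\le\Lambda e^{h-D},\qquad|Vg|\le\Lambda e^{-h-D},\qquad|Hg|\le\Lambda.
$$
Then $|\nu(fg)-\nu(f)\nu(g)|\le C\Lambda e^{-D/4}$.
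\end{lemma}

\begin{proof}
Composing both functions with $a_{-h}$ and using \eqref{eq:rel}, we may assume $h=0$. For $|s|,|s'|\le e^{D/2}$ and $|t|\le e^{-D/4}$ we have
$$
\int f(y)\,g(v_{s'}a_tu_sy)\,\rd\nu=\int f(u_{-s}y)\,g(v_{s'}a_ty)\,\rd\nu=\nu(fg)+O(\Lambda e^{-D/4}).
$$
The elements $v_{s'}a_tu_s$ with these parameters fill a set of Haar measure comparable to $e^{3D/4}$. Its normalized indicator function $\beta$ satisfies $\|\beta\|_{3/2}\le Ce^{-D/4}$. We average the last formula against $\beta$ and apply Theorem \ref{thm:KS}.
\end{proof}

We say that $f\in C^1(Y)$ has {\em level $h$ with constant $\Lambda$} in the factor $G_j$ if
$$
|f|\le1,\qquad|Uf|\le\Lambda e^{h},\qquad|Vf|\le\Lambda e^{-h},\qquad|Hf|\le\Lambda.
$$
Let $\|\psi\|_{C^1}\le1$, $W\in G$ and $j\geq1$. By \eqref{eq:rel}, the function $y\mapsto\psi(Wa(\tau)y)$ has level $\tau^j$ with constant $C\|W\|^2$. Composition with an element of another factor changes neither the level nor the constant.

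\begin{corollary}\label{cor:coef}
For every $g=(g^1,\dots,g^d)\in G$ and every $j\geq1$, we have $|\nu(\rho\cdot\rho\circ g)|\le C\|g^j\|^{-1/4}$.
\end{corollary}

\begin{proof}
Write $g^j=ka_hk'$ with rotations $k,k'$ and $e^{h/2}=\|g^j\|$. After the substitution $y\mapsto k'^{-1}y$, the two functions have levels $0$ and $h$ with bounded constants. Apply Lemma \ref{lem:dec} at the midpoint of these levels, with $D=h/2$.
\end{proof}

\subsection{Passing to a power}

The integer $L$ in Theorem \ref{criterion} serves only to make the correlations of $\rho$ small at all non-zero times.

\begin{lemma}\label{lem:power}
Let $A$ be quasi-diagonal and let $L$ be large. After replacing $(\alpha,A)$ by $(L\alpha,A_L)$, the cocycle is still quasi-diagonal, and for all $x\in\T$ and $1\le j\le d$,
\begin{equation}\label{eq:dom}
\sum_{s\ne0}\ \sup_{g\in G_j}\big|\nu\big(\rho\cdot\rho\circ(gA_s(x))\big)\big|\le\frac1{12}\|\rho\|_2^2.
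\end{equation}
\end{lemma}

\begin{proof}
The number $L\alpha$ is badly approximable. For the first claim use the maps $W_{Ls},\tau_{Ls}$ that correspond to the length $Ln$. By (\textbf{A})--(\textbf{C}), for large $|s|$ two components of $A_s(x)$ have norm at least $\exp(c|s|^{1-\eps})$. One of them is not the $j$-th, and so it is unchanged by $g$. By Corollary \ref{cor:coef}, the $s$-th term in \eqref{eq:dom} for the original cocycle is at most $C\exp(-c|s|^{1-\eps})$. The sum over the non-zero multiples of $L$ therefore tends to $0$ as $L\to\infty$.
\end{proof}

In Sections \ref{sec:small}--\ref{sec:proof} we assume that $A$ is quasi-diagonal and satisfies \eqref{eq:dom}, and we write $T=T_A$.

\subsection{Cumulants}

The joint cumulant of bounded complex functions $f_1,\dots,f_r$ on $(Y,\nu)$ is
\begin{equation}\label{eq:cum}
\kappa(f_1,\dots,f_r)=\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{I\in\pi}\nu\Big(\prod_{i\in I}f_i\Big),
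\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,r\}$. It is symmetric and multilinear. The same expression vanishes for random variables that split into two non-empty independent groups. Counting ordered partitions gives $\sum_\pi|\pi|!\le r^r$.

Let $S^{[r]}$ stand for $r$ entries equal to $S$, and put
$$
\cC(z)=\sum_{r\ge1}\kappa(S^{[r]})\frac{z^r}{r!},\qquad
\cC_f(z)=\sum_{r\ge0}\kappa(f,S^{[r]})\frac{z^r}{r!},\qquad
\cC_{f,g}(z)=\sum_{r\ge0}\kappa(f,g,S^{[r]})\frac{z^r}{r!}.
$$
Cumulants are the derivatives at the origin of the logarithm of the moment generating function. Differentiating $\nu(e^{zS+t_1f+t_2g})$ in $t_1$ and $t_2$ at $0$, we obtain the identity of power series
\begin{equation}\label{eq:gen}
\nu(fg\,e^{zS})=e^{\cC(z)}\big(\cC_f(z)\,\cC_g(z)+\cC_{f,g}(z)\big).
\end{equation}

\section{Expansions for conditional measures}\label{sec:small}

For functions on $Z$, we write $\kappa_x$ for the cumulant of their restrictions to the fiber $\{x\}\times Y$. Since $\nu$ is invariant, composing all entries with $T^s$ amounts to replacing $x$ by $x+s\alpha$. The {\em spread} of a finite list of times is the difference between the largest and the smallest of them.

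\begin{lemma}\label{lem:cum}
Let $\phi_1,\dots,\phi_r\in C^\infty(Z)$, and let $s_1,\dots,s_r\in\Z$ have spread $D$. Then for every $k\ge0$,
$$
\big|\partial_x^k\,\kappa_x(\phi_1\circ T^{s_1},\dots,\phi_r\circ T^{s_r})\big|\le C_k\,r^{r+k+1}\exp\Big(C_kD^\eps-\frac{cD^{1-\eps}}{r}\Big)\prod_{i=1}^r\|\phi_i\|_{C^{k+1}},
$$
where $C_k$ and $c$ do not depend on $r$.
\end{lemma}

\begin{proof}
We may assume that the norms are at most $1$ and that $\min s_i=0$. Apply Definition \ref{def:qd} with $n=\max(D,1)$ and substitute $y\mapsto W_0(x)y$. The entries become
$$
\phi_i\big(x+s_i\alpha,\ W_{s_i}(x)\,a(\tau_{s_i}(x))\,y\big).
$$
By (\textbf{B}), each derivative in $x$ of such an entry, of order at most $k$, has the form $\psi(a(\tau_{s_i}(x))y)$ with $\|\psi\|_{C^1(Y)}\le\Lambda:=C_k\exp(C_kD^\eps)$. Here we use that the diagonal group is abelian, so that differentiating $a(\tau_{s_i}(x))$ only produces the diagonal vector fields multiplied by derivatives of $\tau_{s_i}$.

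By multilinearity, the $k$-th derivative of the cumulant is a sum of $r^k$ cumulants. In each of them at most $k$ entries are differentiated, and the other entries are bounded by $1$. We divide the differentiated entries by $\Lambda$. At the cost of a factor $r^k\Lambda^k$, it then suffices to fix $x$ and estimate $\kappa(f_1,\dots,f_r)$, where $f_i$ has level $\tau^j_{s_i}(x)$ with constant $C\Lambda$ in every factor $G_j$, $j\ge1$.

For bounded $D$ we use the trivial bound $r^r$. For large $D$, choose $j$ with $|\tau_D^j(x)|\ge cD^{1-\eps}$. Both $0$ and $\tau_D^j(x)$ occur as levels. Hence there is an open interval of length at least $cD^{1-\eps}/r$ which contains no level and has levels on both sides. It splits the indices into two non-empty groups $I_-$ and $I_+$. By Lemma \ref{lem:dec}, for every set $I$ of indices,
$$
\Big|\nu\Big(\prod_{I}f_i\Big)-\nu\Big(\prod_{I\cap I_-}f_i\Big)\,\nu\Big(\prod_{I\cap I_+}f_i\Big)\Big|\le Cr\Lambda\exp(-cD^{1-\eps}/r).
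$$
If every moment in \eqref{eq:cum} is replaced by this product, the result is zero. So the cumulant is at most $r^r$ times the last bound.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $f=\phi$ and $g=\psi\circ T^n$, where $\phi,\psi\in C^\infty(Z)$ have $C^1$ norm at most $1$. Then for all $x$ and all $n,r\ge1$,
$$
|\kappa_x(S_n^{[r]})|\le n(Cr)^{5r},\qquad
|\kappa_x(f,S_n^{[r]})|+|\kappa_x(g,S_n^{[r]})|+|\kappa_x(f,g,S_n^{[r]})|\le(Cr)^{5r}.
$$
\end{lemma}

\begin{proof}
Expand each $S_n$. In the last three cumulants the time of at least one entry is fixed. In the first one we fix the time of the first entry, which can be done in $n$ ways. There are then at most $(2D+1)^r$ terms of spread $D$. Each term is at most $(Cr)^r$ by \eqref{eq:cum}. By Lemma \ref{lem:cum} it is at most $(Cr)^re^{-\sqrt D}$ when $D\ge Cr^4$. It remains to note that
$$
\sum_{D\le Cr^4}(2D+1)^r+\sum_{D\ge0}(2D+1)^re^{-\sqrt D}\le(Cr)^{4r}.\qedhere
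$$
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\phi\in C^\infty(Z)$, $r\ge1$ and $S_n\phi=\sum_{s=0}^{n-1}\phi\circ T^s$. There are a constant $\lambda_r$ and functions $b_r,b_r'\in C^\infty(\T)$ such that, uniformly in $x$,
$$
\kappa_x\big((S_n\phi)^{[r]}\big)=n\lambda_r+b_r(x)+b_r'(x+n\alpha)+O(n^{-\infty}).
$$
Moreover $\lambda_1=\int\phi\,\rd\mu$, and $\lambda_2>0$ if $\phi=\rho$.
\end{lemma}

\begin{proof}
Let $k_D(x)$ be the sum of $\kappa_x(\phi\circ T^{s_1},\dots,\phi\circ T^{s_r})$ over all tuples with minimum $0$ and maximum $D$. By Lemma \ref{lem:cum}, every $C^k$ norm of $k_D$ is $O(D^{-\infty})$. So the functions
$$
k=\sum_{D\ge0}k_D,\qquad k'(x)=\sum_{D\ge1}\sum_{s=1}^Dk_D(x-s\alpha)
$$
are smooth, and
$$
\kappa_x\big((S_n\phi)^{[r]}\big)=\sum_{D<n}\ \sum_{s=0}^{n-1-D}k_D(x+s\alpha)=\sum_{s=0}^{n-1}k(x+s\alpha)-k'(x+n\alpha)+O(n^{-\infty}).
$$
Put $\lambda_r=\int k\,\rd x$. Since $\alpha$ is badly approximable, Fourier series give a smooth $b$ with $k(x)-\lambda_r=b(x+\alpha)-b(x)$. This proves the expansion. For $\phi=\rho$, \eqref{eq:dom} gives $\lambda_2=\sum_{s\in\Z}\int X_0X_s\,\rd\mu\ge\frac{11}{12}\|\rho\|_2^2$.
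\end{proof}

For $\phi,\psi\in C^\infty(Z)$, define the twisted correlation on the fiber over $x$ by
$$
J_n(\phi,\psi;x,\xi)=\int_Y\big(\phi\cdot\psi\circ T^n\cdot e^{i\xi S_n}\big)(x,y)\,\rd\nu(y).
$$

\begin{proposition}[Small frequencies]\label{prop:small}
Let $\phi_\xi,\psi_\xi\in C^\infty(Z)$ depend smoothly on $\xi\in[-1,1]$, and let $R>0$. There are a polynomial $\lambda(\xi)=-\frac12\lambda_2\xi^2+O(\xi^3)$ with $\lambda_2>0$, and smooth functions $P,Q$ on $[-1,1]\times\T$, such that
$$
J_n(\phi_\xi,\psi_\xi;x,\xi)=e^{n\lambda(\xi)}P(\xi,x)\,Q(\xi,x+n\alpha)+O(n^{-R})
$$
uniformly for $x\in\T$ and $|\xi|\le n^{-1/2+20\eps}$. Moreover
$$
P(0,x)=\nu(\phi_0(x,\cdot)),\qquad Q(0,x)=\nu(\psi_0(x,\cdot)).
$$
\end{proposition}

\begin{proof}
We may assume that the $C^1$ norms of $\phi_\xi,\psi_\xi$ are at most $1$ and that $n$ is large. Fix $x$ and $\xi$, and let $f,g,S$ be the restrictions of $\phi_\xi,\psi_\xi\circ T^n,S_n$ to the fiber over $x$. Put
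$$
N=2\lceil n^{1/100}\rceil,\qquad z_0=\sqrt{N/n}.
$$
Then $|\xi|/z_0\le n^{-3/1000}$ and $z_0(CN)^5\le n^{-2/5}$.

Truncate the four series on the right of \eqref{eq:gen} after degree $N$, and let $\mathcal M(z)$ be the resulting entire function. Its Taylor coefficients of degree $r\le N$ are $\nu(fgS^r)/r!$. We have $\nu(S)=0$. So by Lemma \ref{lem:growth}, on the disc $|z|\le z_0$ the truncation of $\cC$ is at most $Cn|z|^2\le CN$, and the other three truncations are bounded. Hence $|\mathcal M|\le e^{CN}$ on this disc. In the special case $f=g=1$, Cauchy's estimate gives
$$
\nu(S^N)/N!\le e^{CN}z_0^{-N}.
$$
Now $J_n=\nu(fge^{i\xi S})$ differs from $\sum_{r<N}(i\xi)^r\nu(fgS^r)/r!$ by at most $|\xi|^N\nu(S^N)/N!$, since $S$ is real and $N$ is even. By Cauchy's estimate, $\mathcal M(i\xi)$ differs from the same sum by at most $2e^{CN}(|\xi|/z_0)^N$. Therefore
$$
J_n=\mathcal M(i\xi)+O(e^{-N}).
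$$

By Lemma \ref{lem:growth} again, there is $r_0=r_0(R)\geq2$ such that the terms of degree greater than $r_0$ contribute $O(n^{-R})$ to each of the four truncated series at $z=i\xi$. For $r\le r_0$ we use Lemma \ref{lem:linear} with $\phi=\rho$, together with the formulas
$$
\kappa(f,S^{[r]})=p_r(\xi,x)+O(n^{-\infty}),\qquad
\kappa(g,S^{[r]})=p_r'(\xi,x+n\alpha)+O(n^{-\infty}),
$$
$$
\kappa(f,g,S^{[r]})=O(n^{-\infty}).
$$
Here
$$
p_r=\sum_{s_1,\dots,s_r\ge0}\kappa_x(\phi_\xi,X_{s_1},\dots,X_{s_r}),\qquad
p_r'=\sum_{s_1,\dots,s_r<0}\kappa_x(\psi_\xi,X_{s_1},\dots,X_{s_r}).
$$
These formulas, and the smoothness of $p_r,p'_r$ in $(\xi,x)$, follow from Lemma \ref{lem:cum}. We set
$$
\lambda(\xi)=\sum_{r=2}^{r_0}\lambda_r\frac{(i\xi)^r}{r!},\qquad
P=\exp\Big(\sum_{r=2}^{r_0}b_r\frac{(i\xi)^r}{r!}\Big)\sum_{r=0}^{r_0}p_r\frac{(i\xi)^r}{r!},
$$
and define $Q$ in the same way with $b_r',p_r'$. Since $\operatorname{Re}\lambda(\xi)\le0$ for small $\xi$, all the factors are bounded, and the total error is $O(n^{-R})$.
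\end{proof}

\section{Decay of twisted correlations}\label{sec:large}

\begin{proposition}[Large frequencies]\label{prop:large}
For all large $n$, all $x\in\T$ and all $\xi$ with $n^{-1/2+10\eps}\le|\xi|\le n$,
$$
|J_n(\phi,\psi;x,\xi)|\le\exp(-n^{\eps})\,\|\phi\|_{C^1}\|\psi\|_{C^1}.
$$
\end{proposition}

The proof takes up this section. Fix $n,x,\xi$, assume that both norms are at most $1$, and put
$$
\ell=n^{2\eps}.
$$
Apply Definition \ref{def:qd}, and choose $j$ with $|\tau_n^j(x)|\ge cn^{1-\eps}$. All levels and one-parameter groups below refer to $G_j$. Write $h_s=\tau_s^j(x)$.

We restrict to the fiber over $x$ and substitute $y\mapsto W_0y$. Then $X_s(y)=\rho(W_sa(\tau_s)y)$ has level $h_s$, and the two observables have levels $h_0$ and $h_n$. By (\textbf{B}), all the constants are at most $e^\ell/n^2$. Let $f$ be the observable with the lower level $h_-$, and $g$ the one with the higher level $h_+$. Thus
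$$
J_n=\nu(fF),\qquad F=g\,e^{i\xi S},\qquad S=\sum_{s<n}X_s,\qquad h_+-h_-\ge cn^{1-\eps}.
$$

\subsection{Averaging along horocycles}

Let $\gamma$ be the standard Gaussian measure on $\R$, and define
$$
\mathcal P_hF(y)=\int F(u_{e^{-h}\sigma}y)\,\rd\gamma(\sigma).
$$
In the spectral representation of the flow $u_s$, this operator is multiplication by the function $\omega\mapsto\exp(-e^{-2h}\omega^2/2)$. This function is positive and increases with $h$. Hence
\begin{equation}\label{eq:mono}
\|\mathcal P_{h'}F-\mathcal P_hF\|_2^2\le\|\mathcal P_{h'}F\|_2^2-\|\mathcal P_hF\|_2^2\qquad\text{for }h\le h'.
\end{equation}
The main step is a lower bound for the left side.

\begin{lemma}\label{lem:loss}
Let $[h-20\ell,h+20\ell)\subset[h_-,h_+]$, and let $N$ be the number of times $0\leq s<n$ for which $h_s$ lies in the first interval. Put $w=\mathcal P_{h-20\ell}F$ and $w'=\mathcal P_{h+20\ell}F$. Then
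$$
\|w'-w\|_2\ge c\,\frac{\min(|\xi|,1)}{N^2}\,\|w'\|_2-e^{-\ell}.
$$
\end{lemma}

To prove it we compose all functions with $a_{-h}$. This subtracts $h$ from all levels and from the indices of the operators $\mathcal P$, so we may assume $h=0$. By (\textbf{A}) there is a time $s_*<n$ with $|h_{s_*}|\le C_0$. In particular $N\ge1$. Put
$$
z=e^{-i\xi S}w',\qquad\delta=2\|w'-w\|_2+e^{-\ell}.
$$

\begin{lemma}\label{lem:inv}
For $|s|\le e^{4\ell}$ we have $\|w'\circ u_s-w'\|_2\le\delta$ and $\|z\circ v_s-z\|_2\le\delta$.
\end{lemma}

\begin{proof}
The function $w$ is a Gaussian average of $F$ over the length $e^{20\ell}$, and $|F|\leq1$. So $|w\circ u_s-w|\le Ce^{-16\ell}$, which gives the first bound.

For the second, write $S=S_-+S_+$, where $S_-$ consists of the terms with $h_s\le10\ell$. Put $E=ge^{i\xi S_+}$. Since $|\xi|\le n$ and $h_+\ge20\ell$,
$$
|Ue^{i\xi S_-}|\le e^{11\ell},\qquad|Ve^{i\xi S_+}|\le e^{-9\ell},\qquad|VE|\le2e^{-9\ell},\qquad|HE|\le2e^{\ell}.
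$$
The first inequality gives
$$
z=e^{-i\xi S_+}\,\mathcal P_{20\ell}E+O(e^{-9\ell})
$$
everywhere on $Y$. By the second, composition with $v_s$ changes $e^{-i\xi S_+}$ by at most $e^{-5\ell}$.

It remains to treat $\mathcal P_{20\ell}E$. Let $t=e^{-20\ell}\sigma$ with $|\sigma|\le e^\ell$. Then $|st|\le e^{-15\ell}$. By \eqref{eq:comm} and the last two inequalities,
$$
E(u_tv_sy)=E(u_{t/(1+st)}y)+O(e^{-5\ell}).
$$
On this range, the substitution $\sigma\mapsto\sigma/(1+se^{-20\ell}\sigma)$ changes the Gaussian density by a factor $1+O(e^{-13\ell})$. The Gaussian measure of $\{|\sigma|>e^\ell/2\}$ is much smaller than $e^{-5\ell}$. Hence $(\mathcal P_{20\ell}E)\circ v_s=\mathcal P_{20\ell}E+O(e^{-5\ell})$.
\end{proof}

\subsection{A periodic cycle functional}

Put $p=e^\ell$, $p'=2p+p^3$ and $b=p/(2+p^2)$. Multiplying out, one checks that
$$
u_pv_pu_p=v_bu_{p'}v_b.
$$
So the elements
$$
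g_0=I,\quad g_1=u_pg_0,\quad g_2=v_pg_1,\quad g_3=u_pg_2,\quad g_4=v_{-b}g_3,\quad g_5=u_{-p'}g_4
$$
form a closed hexagon, with $v_{-b}g_5=g_0$. Its sides lie alternately along $u$ and $v$, and all their parameters are at most $e^{4\ell}$ in absolute value. Define
$$
\Theta=\sum_{k=0}^5(-1)^k\,S\circ g_k.
$$

\begin{lemma}\label{lem:cycle}
We have $\|e^{i\xi\Theta}-1\|_2\ge c\min(|\xi|,1)/N^2$.
\end{lemma}

\begin{proof}
We first show that $\|\Theta\|_2\ge c$, by pairing $\Theta$ with $X_{s_*}\circ g_1$. Up to signs, the pairing is the sum of the numbers
$$
\nu\big((X_s\circ g_k)\cdot(X_{s_*}\circ g_1)\big),\qquad0\le s<n,\quad0\le k\le5.
$$
Each of them equals $\nu(\rho\cdot\rho\circ\tilde g)$ for some $\tilde g\in G_j\,A_{s-s_*}(x+s_*\alpha)$. There are three kinds of terms.
\begin{itemize}
\item The term with $s=s_*$ and $k=1$ equals $\|\rho\|_2^2$.
\item By \eqref{eq:dom}, the terms with $s\ne s_*$ contribute at most $\frac6{12}\|\rho\|_2^2$ in total.
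\item For $s=s_*$ and $k\ne1$, the element $\tilde g$ is the conjugate of $g_kg_1^{-1}$ by a matrix of $G_j$ of norm at most $\exp(Cn^\eps)$. The five matrices $g_kg_1^{-1}$ are
$$
u_{-p},\qquad v_p,\qquad u_pv_p,\qquad v_{-b}u_pv_p,\qquad v_bu_{-p},
$$
and each has norm at least $p=\exp(n^{2\eps})$. By Corollary \ref{cor:coef}, these terms tend to $0$ as $n\to\infty$.
\end{itemize}
Thus $\|\Theta\|_2\ge\|\rho\|_2/3$ for large $n$.

Next we rule out that $\xi\Theta$ is concentrated near $2\pi\Z$. This is where $G_0$ is used. We have $\nu(\Theta)=0$, so by Lemma \ref{lem:gap} one of the two unipotent vector fields $\mathcal D$ of $G_0$ satisfies $\|\mathcal D\Theta\|_2\ge c$. Since $G_0$ commutes with $G$, the functions $\mathcal D\Theta$ and $\mathcal D^2\Theta$ are given by the same formula as $\Theta$, with $\mathcal D\rho$ and $\mathcal D^2\rho$ in place of $\rho$.

Consider the contribution of one time $s$ to either of these functions. If $h_s<-20\ell$, group its six terms in pairs along the $u$-sides of the hexagon. If $h_s\ge20\ell$, group them along the $v$-sides. In both cases the contribution is $O(e^{-15\ell})$. Each of the remaining $N$ times contributes $O(1)$. Hence $|\mathcal D\Theta|+|\mathcal D^2\Theta|\le CN$. Integration by parts gives
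$$
c\,\xi^2\le\|\mathcal De^{i\xi\Theta}\|_2^2=-\big\langle\mathcal D^2e^{i\xi\Theta},\,e^{i\xi\Theta}-1\big\rangle\le C\big(|\xi|N+\xi^2N^2\big)\,\|e^{i\xi\Theta}-1\|_2,
$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loss}]
Put $g_6=g_0$. By Lemma \ref{lem:inv} and the invariance of $\nu$,
$$
\big\|z\circ g_{k+1}-e^{i\xi(S\circ g_k-S\circ g_{k+1})}\,z\circ g_k\big\|_2\le\delta\quad\text{for }k=0,2,4,
$$
$$
\|z\circ g_{k+1}-z\circ g_k\|_2\le\delta\quad\text{for }k=1,3,5.
$$
Going once around the hexagon, we get $\|(e^{i\xi\Theta}-1)z\|_2\le6\delta$.

Lemma \ref{lem:inv} also shows that $|z|=|w'|$ changes by at most $\delta$ in $L^2$ under $u_s$ and $v_s$, $|s|\le1$. By Lemma \ref{lem:gap}, $|z|$ is within $C\delta$ of its mean in $L^2$, and hence within $2C\delta$ of the constant $\|w'\|_2$. Consequently
$$
\|w'\|_2\,\|e^{i\xi\Theta}-1\|_2\le C\delta.
$$
Together with Lemma \ref{lem:cycle}, this is the claim.
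\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Let $k_*=\lfloor(h_+-h_-)/40\ell\rfloor$, so that $k_*\ge cn^{1-3\eps}$. For $1\le k\le k_*$ put
$$
t_k=h_-+40\ell k,\qquad m_k=\|\mathcal P_{t_k}F\|_2.
$$
By \eqref{eq:mono}, $m_1\le m_2\le\dots\le1$. Since $f$ has level $h_-$, we have $|\mathcal P_{t_1}f-f|\le e^{-\ell}$. Also $\nu(\mathcal P_{t_1}f\cdot F)=\nu(f\cdot\mathcal P_{t_1}F)$. Therefore
$$
|J_n|\le m_1+e^{-\ell},
$$
and it suffices to prove that $m_1\le e^{-\ell/2}$.

Suppose not. The intervals $[t_k,t_{k+1})$ are disjoint. So at least half of them contain $h_s$ for at most $Cn^{3\eps}$ times $s$. For each such $k$, Lemma \ref{lem:loss} gives
$$
\|\mathcal P_{t_{k+1}}F-\mathcal P_{t_k}F\|_2\ge c\,n^{-1/2+4\eps}\,m_{k+1}.
$$
Here the error $e^{-\ell}$ has been absorbed, using $m_{k+1}>e^{-\ell/2}$. By \eqref{eq:mono}, it follows that $m_k^2\le(1-cn^{-1+8\eps})\,m_{k+1}^2$. Multiplying these inequalities, we obtain $m_1^2\le\exp(-cn^{5\eps})<e^{-\ell}$, a contradiction.
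\end{proof}

\section{Proof of Theorem \ref{criterion}}\label{sec:proof}

By Lemma \ref{lem:power} we may work under the assumptions of the last two sections. So $(K_t,M,m)$ is the special flow over $T$ under $1+\rho$.

\subsection{Notation and setup}

Fix $\Phi,\Psi\in C^\infty(M)$ and put $I(t)=\int\Phi\cdot\Psi\circ K_t\,\rd m$. We will show that
\begin{equation}\label{eq:goal}
I(t)=\int\Phi\,\rd m\int\Psi\,\rd m+O(t^{-\infty}).
\end{equation}
This is enough. Indeed, by the Banach--Steinhaus theorem, a pointwise bounded family of continuous bilinear forms on the Fr\'echet space $C^\infty(M)$ is equicontinuous. We apply this to $t^R$ times the correlation at time $t$, and use the density of $C^\infty$ in $C^k$.

Using a partition of unity, choose $\phi,\psi\in C_c^\infty(Z\times\R)$ whose sums over the fibers of the covering $Z\times\R\to M$ are $\Phi$ and $\Psi$. For large $t$,
$$
I(t)=\sum_{n\geq0}\int_Z\int_\R\phi(z,s)\,\psi\big(T^nz,\ s+t-n-S_n(z)\big)\,\rd s\,\rd\mu(z).
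$$
Since $|S_n|\le n/2$, only $n\in[t/2,3t]$ contribute. Fix a smooth function $\chi$, supported in $[1/4,4]$ and equal to $1$ on $[1/2,3]$. Put
$$
\phi_\xi(z)=\int\phi(z,s)e^{-i\xi s}\,\rd s,\qquad\psi_\xi(z)=\int\psi(z,s)e^{i\xi s}\,\rd s.
$$
These functions depend smoothly on $\xi$, and their $C^1$ norms are $O(|\xi|^{-\infty})$ as $|\xi|\to\infty$. By Fourier inversion,
\begin{equation}\label{eq:fourier}
I(t)=\frac1{2\pi}\sum_n\chi(n/t)\int_\R e^{i\xi(n-t)}\int_\T J_n(\phi_\xi,\psi_\xi;x,\xi)\,\rd x\,\rd\xi.
\end{equation}

\subsection{Reduction to a neighborhood of zero frequency}

Fix $R$ and put $\xi_0=t^{-1/2+15\eps}$. The frequencies $|\xi|>n$ contribute $O(t^{-\infty})$ to \eqref{eq:fourier}, by the decay of $\phi_\xi$. The frequencies $\xi_0\le|\xi|\le n$ contribute $O(t^{-\infty})$, by Proposition \ref{prop:large}. For $|\xi|\le\xi_0$ we apply Proposition \ref{prop:small}. Expanding $P$ and $Q$ in Fourier series in $x$ gives
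$$
\int_\T P(\xi,x)\,Q(\xi,x+n\alpha)\,\rd x=\sum_{k\in\Z}c_k(\xi)\,e^{2\pi ikn\alpha}.
$$
Here $c_k(\xi)=O(|k|^{-\infty})$ uniformly in $\xi$, the function $c_0$ is smooth, and
$$
c_0(0)=\int\phi_0\,\rd\mu\int\psi_0\,\rd\mu=\int\Phi\,\rd m\int\Psi\,\rd m.
$$
The terms with $|k|>t^{1/4}$ contribute $O(t^{-\infty})$.

Let $\mathcal E(\zeta)=\int\chi(w/t)e^{w\zeta}\,\rd w$. Integration by parts shows that, for every $r$,
\begin{equation}\label{eq:E}
|\mathcal E(\zeta)|\le C_r\,t\,(1+t|\zeta|)^{-r}\qquad\text{when }\operatorname{Re}\zeta\le0.
\end{equation}
Applying the Poisson summation formula to the sum over $n$, we get
$$
I(t)=\frac1{2\pi}\int_{|\xi|\le\xi_0}e^{-i\xi t}\sum_{|k|\le t^{1/4}}\ \sum_{l\in\Z}c_k(\xi)\,\mathcal E\big(i\xi+\lambda(\xi)+2\pi i(k\alpha-l)\big)\,\rd\xi+O(t^{1-R}).
$$
On this range $\operatorname{Re}\lambda(\xi)\le0$ and $|\lambda(\xi)|\le|\xi|/2$. If $(k,l)\ne(0,0)$, then $|k\alpha-l|\ge ct^{-1/4}$, which is much larger than $\xi_0$. By \eqref{eq:E}, all these terms together contribute $O(t^{-\infty})$. For $k=l=0$, the same is true of the range $|\xi|\ge t^{-3/4}$. Thus
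\begin{equation}\label{eq:last}
I(t)=\frac1{2\pi}\int_{|\xi|\le t^{-3/4}}\int_\R\chi(w/t)\,e^{i\xi(w-t)}\,c_0(\xi)\,e^{w\lambda(\xi)}\,\rd w\,\rd\xi+O(t^{1-R}).
\end{equation}

\subsection{Concluding the proof}

On the domain of integration in \eqref{eq:last} we have $|w\lambda(\xi)|\le Ct^{-1/2}$. Since $\lambda(\xi)=O(\xi^2)$, Taylor's formula gives a finite expansion
$$
c_0(\xi)\,e^{w\lambda(\xi)}=\sum_{p\ge2q\geq0}c_{p,q}\,\xi^pw^q+O(t^{-R}),\qquad c_{0,0}=c_0(0),
$$
whose coefficients do not depend on $t$. In each term we may extend the integral over $\xi$ to all of $\R$, with an error $O(t^{-\infty})$, by the same integration by parts as in \eqref{eq:E}. By Fourier inversion, the term with indices $(p,q)$ then equals
$$
c_{p,q}\,(i\partial_w)^p\big[w^q\chi(w/t)\big]\Big|_{w=t}.
$$
As $\chi=1$ near $1$, this vanishes when $p>q$. Since $p\geq 2q$, only $p=q=0$ remains. Hence $I(t)=c_0(0)+O(t^{1-R})$. As $R$ was arbitrary, this proves \eqref{eq:goal} and Theorem \ref{criterion}. \qed

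\section{Quasi-diagonal cocycles}

In this section we prove Theorem \ref{existence}, and then deduce Theorem \ref{main} and Corollary \ref{cor}. For matrix-valued functions on $\T$ we use the norms $\|B\|_{C^r}=\sum_{l\le r}\|B^{(l)}\|_\infty/l!$. They are submultiplicative and invariant under rotations of $\T$. If $B$ takes values in $\SL_2(\R)$, then $B$ and $B^{-1}$ have the same norms.

Since $\alpha$ is badly approximable, we can choose denominators $q_1<q_2<\dots$ of its convergents, with $q_1$ large, such that
$$
q_{k+1}\asymp q_k^{2/\eps},\qquad\omega_k:=\{q_k\alpha\}\asymp1/q_k,\qquad\omega_k<1/100.
$$
Here $\{\cdot\}$ is the fractional part. Thus $q_{k+1}$ is much larger than $q_k$, while every fixed power of $q_{k+4}$ is $\exp(o(q_{k-3}))$.

We label the twelve factors of $G$ by pairs $(i,j)$ with $i\in\{4,5,6,7\}$ and $j\in\{0,1,2\}$. Fix such a pair. The corresponding component of $A$ is built from the indices $k=i,\,i+4,\,i+8,\dots$. For $x\in\T$ and $t\in\R$ put
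$$
\sigma_k(x,t)=\frac{q_k}{q_{k-2}}\cos2\pi\Big(q_kx+t\omega_k+\frac j3\Big),\qquad
\beta_k(x,t)=q_{k-3}\sin4\pi\big(q_{k-2}x+t\omega_{k-2}\big),
$$
$$
\zeta_k=\sigma_k+\beta_{k+4}.
$$
When $t$ is omitted it is understood to be $0$. The term $\sigma_k$ will give the displacement required in (\textbf{C}). The term $\beta_{k+4}$ is much slower, and it will amplify the perturbation made at the next step. We have
\begin{equation}\label{eq:zeta}
\zeta_k(x+\alpha,t)=\zeta_k(x,t+1),\qquad|\partial_t\zeta_k|\le C/q_{k-2}.
\end{equation}

The following lemma replaces the diagonal function $a_{\zeta_k}$ by a function at bounded distance from it, whose increments are strongly contracted by $a_{\beta_k}$.

\begin{lemma}\label{lem:step}
There are smooth maps $g_k:\T\to\SL_2(\R)$ such that the functions
$$
p_k=g_k\,a_{-\zeta_k},\qquad E_k(x)=a_{\beta_k(x)}\,g_k(x+\alpha)\,g_k(x)^{-1}\,a_{-\beta_k(x)}
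$$
satisfy, for every $r$ and with constants independent of $k$,
$$
\|p_k\|_{C^r}\le C_r\,q_k^{C_r},\qquad\|E_k-I\|_{C^r}\le C_r\,q_k^{C_r}\exp(-q_{k-3}/2).
$$
\end{lemma}

\begin{proof}
For $h\in\R$ and $\eta=e^{h/2}$, direct multiplication gives
$$
a_h=u_{\eta-\eta^2}\,v_{-1/\eta}\,u_{\eta-1}\,v_1.
$$
For $l=1,\dots,4$, let $I_l$ be the interval of radius $1/100$ centered at $(2l-1)/8$. Let $\chi_l$ be a smooth function equal to $0$ to the left of $I_l$ and to $1$ to the right of it. Define
$$
\Pi(\theta,h)=u_{\chi_4(\theta)(\eta-\eta^2)}\ v_{-\chi_3(\theta)/\eta}\ u_{\chi_2(\theta)(\eta-1)}\ v_{\chi_1(\theta)}.
$$
Then $\Pi=I$ for $\theta\le1/10$ and $\Pi=a_h$ for $\theta\ge9/10$.

Write $\omega=\omega_{k-2}$. Given $x$, choose $\theta\in(-\frac1{20},\frac{21}{20})$ with $\theta\equiv q_{k-2}x$ modulo $1$, and put
$$
\zeta^-=\zeta_k\Big(x,-\frac\theta\omega\Big),\qquad\zeta^+=\zeta_k\Big(x,\frac{1-\theta}\omega\Big),\qquad g_k(x)=\Pi(\theta,\zeta^+-\zeta^-)\,a_{\zeta^-}.
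$$
If both $\theta$ and $\theta+1$ are admissible, both choices give $a_{\zeta_k(x,-\theta/\omega)}$. So $g_k$ is well defined and smooth. By \eqref{eq:zeta}, the differences $\zeta^\pm-\zeta_k(x)$ are bounded uniformly in $k$. Their derivatives of each order are bounded by a power of $q_k$. This gives the estimate for $p_k$.

Now take $\theta\in[0,1]$. By \eqref{eq:zeta}, the numbers $\zeta^\pm$ do not change when $(x,\theta)$ is replaced by $(x+\alpha,\theta+\omega)$. Hence
$$
g_k(x+\alpha)\,g_k(x)^{-1}=\Pi(\theta+\omega,\zeta^+-\zeta^-)\,\Pi(\theta,\zeta^+-\zeta^-)^{-1}.
$$
This is the identity unless $[\theta,\theta+\omega]$ meets one of the intervals $I_l$. In that case the factors of $\Pi$ with index greater than $l$ are trivial, and those with index less than $l$ cancel. So the product has the form $v_s$ if $l$ is odd and $u_s$ if $l$ is even. The parameter $s$ is bounded, and its derivatives in $x$ are bounded by powers of $q_k$. Moreover $\theta$ is within $1/50$ of $(2l-1)/8$. Therefore $\beta_k(x)\ge q_{k-3}/2$ if $l$ is odd, and $\beta_k(x)\le-q_{k-3}/2$ if $l$ is even. By \eqref{eq:rel}, $E_k(x)$ equals $v_{e^{-\beta_k(x)}s}$ in the first case and $u_{e^{\beta_k(x)}s}$ in the second. The estimate for $E_k$ follows.
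\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Put
$$
\mathsf H_k=g_i\,g_{i+4}\cdots g_k,\qquad\mathsf M_k=\mathsf H_k\,a_{-\zeta_k},\qquad\mathsf N_k=\mathsf M_k\,a_{\sigma_k}=\mathsf H_k\,a_{-\beta_{k+4}}.
$$
The function $\mathsf M_k$ is a product of the $p_l$ with $l\le k$ and the $a_{\zeta_l}$ with $l\le k-4$. We have $\|a_h\|=e^{|h|/2}$ and $\sum_{l\le k-4}\|\zeta_l\|_\infty\leq(1+o(1))q_{k-3}$. So Lemma \ref{lem:step} gives
\begin{equation}\label{eq:MN}
\|\mathsf M_k\|_{C^r}\le C_r\exp(q_{k-3}),\qquad\|\mathsf N_k\|_{C^r}\le C_r\exp(q_k).
\end{equation}

\smallskip
{\em Convergence.} Let $A^{(k)}(x)=\mathsf H_k(x+\alpha)\,\mathsf H_k(x)^{-1}$. By the definition of $E_{k+4}$,
$$
A^{(k+4)}=A^{(k)}\cdot\mathsf N_kE_{k+4}\mathsf N_k^{-1}.
$$
By Lemma \ref{lem:step} and \eqref{eq:MN}, the last factor is within $C_r\exp(-q_{k+1}/3)$ of $I$ in $C^r$. So $A^{(k)}$ converges in $C^\infty$. We take the limit as the component $(i,j)$ of the cocycle, and denote it by $A$ while this pair is fixed. Then
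\begin{equation}\label{eq:tail}
A=A^{(k)}B_k,\qquad\|B_k-I\|_{C^r}\le C_r\exp(-q_{k+1}/3).
\end{equation}

\smallskip
{\em Conditions} (\textbf{A}) {\em and} (\textbf{B}). For bounded $n$ we take $W_s=A_s$ and $\tau_s=0$. For large $n$, let $k\equiv i$ modulo $4$ be the unique index with
\begin{equation}\label{eq:choice}
q_{k-2}\le n^2<q_{k+2}.
\end{equation}
For $0\le s\le n$ put $\tau_s(x)=\zeta_k(x,s)-\zeta_k(x,0)$. Then
$$
A_s^{(k)}(x)=\mathsf H_k(x+s\alpha)\,\mathsf H_k(x)^{-1}=\mathsf M_k(x+s\alpha)\,a_{\tau_s(x)}\,\mathsf M_k(x)^{-1}.
$$
The term $\beta_{k+4}$ hardly moves during this time:
\begin{equation}\label{eq:frozen}
|\beta_{k+4}(x,s)-\beta_{k+4}(x,0)|\le Cn\,q_{k+1}/q_{k+2}\le1.
\end{equation}
Hence $|\tau_s|\le q_k$ and $\|A^{(k)}_s\|_{C^r}\le C_r\exp(q_k)$.

We now insert \eqref{eq:tail} in the product defining $A_s$, and move all factors $B_k$ to the left. This gives $A_s=\tilde B_sA_s^{(k)}$, where $\tilde B_s(x)$ is the product, for $l=s-1,\dots,0$, of the matrices
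$$
A^{(k)}_{s-l}(x+l\alpha)\ B_k(x+l\alpha)\ A^{(k)}_{s-l}(x+l\alpha)^{-1}.
$$
Each of them is within $C_r\exp(-q_{k+1}/4)$ of $I$ in $C^r$, and there are at most $q_{k+2}$ of them. So $\|\tilde B_s\|_{C^r}\le C_r$. Define
$$
W_s(x)=\tilde B_s(x)\,\mathsf M_k(x+s\alpha).
$$
Then $A_s=W_sa_{\tau_s}W_0^{-1}$, and the increments of $\tau_s$ are bounded by \eqref{eq:zeta}. This is (\textbf{A}). Furthermore
$$
\|W_s\|_{C^r}+\|\tau_s\|_{C^r}\le C_r\exp(q_{k-3}),
$$
and $q_{k-3}\le Cq_{k-2}^{\eps/2}\le Cn^\eps$ by \eqref{eq:choice}. This is (\textbf{B}).

\smallskip
{\em Growth.} By the same decomposition and \eqref{eq:zeta},
$$
\sup_x\log\|A_n(x)\|\le Cn^\eps+Cn/q_{k-2}.
$$
This is $o(n)$, because $k\to\infty$ with $n$.

\smallskip
{\em Condition} (\textbf{C}). Given a large $n$, choose $k$, now without any condition modulo $4$, such that $n\omega_k\le1/2<n\omega_{k-1}$. Then $cq_{k-1}\le n\le Cq_k$, so \eqref{eq:choice} holds. Thus $k$ is the index used above in the three factors $(i,j)$ with $i\equiv k$ modulo $4$. In these factors,
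$$
|\sigma_k(x,n)-\sigma_k(x,0)|=\frac{2q_k}{q_{k-2}}\,\sin(\pi n\omega_k)\,\Big|\sin\Big(2\pi q_kx+\pi n\omega_k+\frac{2\pi j}3\Big)\Big|.
$$
For every $x$, the last factor is at least $1/2$ for at least two values of $j$. For these values the whole expression is at least $cn/q_{k-2}\ge cn^{1-\eps}$. Together with \eqref{eq:frozen}, this gives (\textbf{C}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $A$ from Theorem \ref{existence}, and let $(K_t)$ be a rapidly mixing special flow given by Theorem \ref{criterion}. The derivative of $T_A^n$ preserves the tangent bundle of the fibers. It acts on this bundle by $\mathrm{Ad}(A_n(x))$, and it acts isometrically on the quotient. Since $\sup_x\log\|A_n(x)^{\pm1}\|=o(n)$, all Lyapunov exponents of all $T_A$-invariant measures vanish. The exponents of an ergodic measure of the special flow are $0$ and rescalings of the exponents of the corresponding measure on $Z$, so they vanish as well. By Ruelle's inequality \cite{Ru}, entropy is at most the sum of the positive exponents. The variational principle now shows that the topological entropy is zero.
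\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The function $\phi(z)=\int_0^{1+\rho(z)}\Phi(z,s)\,\rd s$ is smooth and has zero mean. By Lemma \ref{lem:linear}, on every fiber the cumulants of $S_n\phi/\sqrt n$ converge to those of a centered Gaussian whose variance $\lambda_2$ does not depend on $x$. So $\phi$ satisfies the central limit theorem for $(T,\mu)$, and so does $\rho$. The map $T$ is ergodic because the flow is mixing.

By \cite[Theorem 1.1]{MT}, for an ergodic special flow with bounded roof and a bounded observable, the central limit theorem for the induced observable and for the roof implies the central limit theorem for the flow. The variance is divided by the mean of the roof, which here is $1$. Finally, take $\Phi(z,s)=\rho(z)\vartheta(s)$, where $\vartheta$ is smooth, supported in $(0,1/2)$ and of integral $1$. Then $\phi=\rho$, and so $\lambda_2>0$.

(2) The product is partially hyperbolic once the expansion of $B$ exceeds $\|DK_1^{\pm1}\|$. It does not have the $K$-property, since $K_1$ is a non-trivial factor of zero entropy. To see that it is rapidly mixing, expand two smooth observables in Fourier series on $\T^2$. The zero modes give a correlation of $K_1$. Every other term pairs a mode $k\ne0$ with the mode $-(B^*)^nk$. Since the eigendirections of $B^*$ have quadratic irrational slopes, one of these two modes has length at least $ce^{cn}$. So the sum of these terms is exponentially small.
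\end{proof}

\end{document}
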